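\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{mthm}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Qi}{\Q_{\infty}}
\newcommand{\Qp}{\Q_{p}}
\newcommand{\Zp}{\Z_{p}}
\newcommand{\Fp}{\F_{p}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\rhob}{\bar{\rho}}
\newcommand{\ur}{\mathrm{ur}}
\newcommand{\crit}{\mathrm{cr}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\GSp}{GSp}
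\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\len}{length}

\begin{document}

\title{Iwasawa invariants of isogeny classes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let $p$ be an odd prime, let $\Qi$ be the cyclotomic $\Zp$-extension of
$\Q$, and let $A$ be an abelian variety over $\Q$ with good ordinary
reduction at $p$. When the $p$-primary Selmer group $\Sel(\Qi,A)$ is
cotorsion over $\Lambda=\Zp[[\Gal(\Qi/\Q)]]$ it has a $\mu$-invariant
$\mu(A)$. A finite Galois submodule of $A[p^{\infty}]$ can force $\mu(A)$
to be positive, but such a contribution is removed by an isogeny.
Greenberg conjectured that for elliptic curves there is no other
contribution, so that every isogeny class contains a curve with $\mu=0$
\cite[Conjecture 1.11]{G2}. The same principle makes sense for all ordinary
representations of $G_{\Q}$, the setting of \cite{G1}; see the introduction
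of \cite{LY} for its history. In this paper we show that it is false for
abelian varieties over $\Q$, at every odd prime.

\begin{mthm}\label{mt1}
Let $p$ be an odd prime and let $m\geq 1$. There are infinitely many isogeny
classes of abelian varieties $A$ over $\Q$, with good ordinary reduction at
$p$, such that:
\begin{enumerate}
\item $V_{p}A$ is irreducible, so that $A$ is simple over $\Q$;
\item $\Sel(\Q,A)$ is finite and $\Sel(\Qi,A)$ is $\Lambda$-cotorsion;
\item $\mu(A')\geq m$ for every $A'$ isogenous to $A$ over $\Q$.
\end{enumerate}
\end{mthm}

In particular, for every member of such a class the $p$-rank of the
Tate--Shafarevich group over the $n$th layer of $\Qi$ is at least
$p^{n}-O(1)$.

The new source of $\mu$-invariants is the matrix
\begin{equation}\label{eq:skew}
\begin{pmatrix}0&-x_{3}&x_{2}\\ x_{3}&0&-x_{1}\\ -x_{2}&x_{1}&0\end{pmatrix}.
\end{equation}
Taking the $x_{i}$ to be independent Galois cohomology classes, we use it to
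define an extension of $\mu_{p}^{3}$ by $\Fp^{3}$. A submodule accounts for
a $\mu$-invariant when the matrices (\ref{eq:skew}) all carry some subspace
into a single subspace of smaller dimension. There is no such subspace. The
Selmer group, on the other hand, is large as soon as one specialization of
(\ref{eq:skew}) over $\Fp((T))$ is singular, and every specialization is.

The theorems of Greenberg--Vatsal \cite{GV}, Emerton--Pollack--Weston
\cite{EPW} and Weston \cite{W} control Iwasawa invariants in a family of
deformations once one member is known to have $\mu=0$. Our second result
shows that in the setting of \cite{W} there may be no such member, even if
the residual image is as large as possible. We write $\Sel_{\crit}$ for the
critical Selmer group of \cite{W}.

\begin{mthm}\label{mt2}
Let $K$ be an imaginary quadratic field in which $3$ splits. There is a
surjective representation $\rhob:G_{K}\to\GL_{2}(\F_{3})$, isomorphic to
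$E[3]$ for infinitely many elliptic curves $E/K$ with good ordinary
reduction above $3$, with the following properties.
\begin{enumerate}
\item No nearly ordinary deformation of $\rhob$ has $\Sel_{\crit}$
cofinitely generated over $\Z_{3}$. In particular, $\Sel(K_{\infty},E)[3]$
is infinite for each of these curves.
\item Infinitely many deformations arising from abelian varieties have
$\Sel_{\crit}$ cotorsion, and hence have $\mu>0$.
\item Some deformation has $\Sel_{\crit}$ of positive corank over the
Iwasawa algebra. Thus \cite[Conjecture 1.7]{W} is false.
\end{enumerate}
\end{mthm}

We do not decide Greenberg's conjecture for elliptic curves over $\Q$. The
varieties of Theorem~\ref{mt1} are not geometrically simple and we have no
control of their dimension. In Theorem~\ref{mt2} we prove cotorsion for
twists of the curves $E$, but not for the curves themselves.

For elliptic curves over $\Q$ the conjecture has recently been proved for all
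but finitely many $p$ by Geng and Zhai \cite{GZ}. Its analytic form has been
proved for $p=2,3$ by He and Yan \cite{HY}, and Lin and Yin \cite{LY} have
announced it when $E[p]$ is reducible. The closest earlier work is that of
Drinen \cite{D1,D2}, who studied the lower bounds for $\mu$ given by finite
submodules and showed that the conjecture fails over general number fields.
Theorem~\ref{mt2} is a result of that kind: its $\mu$-invariant comes from a
submodule of a Weil restriction. It uses an even representation of $G_{\Q}$,
whose special behavior over imaginary quadratic fields was pointed out by
Calegari and Mazur \cite{CM}. We know of no earlier example, like those of
Theorem~\ref{mt1}, over $\Q$ itself. The matrix (\ref{eq:skew}) is the
standard example of a linear matrix whose commutative and noncommutative
ranks differ \cite{FR}, and our notion of semistability is modeled on King's
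\cite{King}.

A counterexample must have cotorsion Selmer group, and no Euler system is
available for our varieties. In Section~\ref{s1} we obtain cotorsion by
twisting by a character of $p$-power order, which preserves the residual
representation. The choice of auxiliary primes follows Mazur and Rubin
\cite{MR}; to allow reducible $p$-torsion we work with an annihilator in a
group ring. Section~\ref{s2} contains the construction based on
(\ref{eq:skew}). In Section~\ref{s3} we lift it to abelian varieties and prove
both theorems.

\section{Selmer groups}\label{s1}

For an abelian variety $B$ over a field $F\subset\bar{\Q}$ we write
$\Sel(F,B)$ and $\Sel_{p^{n}}(F,B)$ for the usual Selmer groups with
coefficients in $B[p^{\infty}]$ and $B[p^{n}]$. If $F$ is a number field and
$B$ has good ordinary reduction above $p$, Mazur's control theorem
\cite{Mazur} says that the maps
$\Sel(F_{n},B)\to\Sel(F_{\infty},B)^{\Gal(F_{\infty}/F_{n})}$ along the
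cyclotomic $\Zp$-extension have finite kernels and cokernels of bounded
order. In particular $\Sel(F_{\infty},B)$ is cotorsion if $\Sel(F,B)$ is
finite.

\subsection{Twists}

For a character $\psi$ of $G_{F}$ of $p$-power order, let
$B_{\psi}=\Z[\psi]\otimes B$ be the twist of \cite{MRS}. Its Tate module is
$T_{p}B\otimes\Zp[\psi]$, with $G_{F}$ acting on the second factor by $\psi$.
Thus $B_{\psi}[p]$ is a successive extension of copies of $B[p]$. If $L/F$ is
cyclic of $p$-power degree, then $\Res_{L/F}B$ is isogenous to the product of
the $B_{\psi}$, with one character $\psi$ of $\Gal(L/F)$ of each order.

\begin{theorem}\label{thm:twist}
Let $B$ be a principally polarized abelian variety of dimension $g$ over a
number field $F$, such that the image of $G_{F}$ is open in
$\GSp_{2g}(\Zp)$. Let $S$ be a finite set of primes of $F$. There is a
character $\psi$ of $G_{F}$ of $p$-power order such that:
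\begin{enumerate}
\item $\psi$ is trivial on the decomposition groups at $S$;
\item $\psi$ is ramified at a prime $\q_{0}$ of degree one, and at no other
prime of the same residue characteristic;
\item $\Sel(F,B_{\psi})$ is finite.
\end{enumerate}
\end{theorem}

The proof occupies the rest of this section. Enlarge $S$ so that it generates
the class group and contains the primes above $p$ and the primes of bad
reduction. Put $T=T_{p}B$ and $V=T\otimes\Qp$.

\subsection{Auxiliary primes}

Let $U$ be the group of $S$-units of $F$ and set
$$F'=F(\mu_{p^{\infty}},U^{1/p^{\infty}}),\qquad F''=F'(B[p^{\infty}]).$$
As $F'/F$ is metabelian and $\mathfrak{sp}_{2g}$ is perfect, the image of
$G_{F'}$ is open in $\Sp_{2g}(\Zp)$. We may therefore choose
$\tau_{0},\tau\in G_{F'}$ such that $\tau_{0}$ has no eigenvalue $1$ on $V$
and $\tau$ is a regular unipotent, so that $\dim V/(\tau-1)V=1$. For the same
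reason $B(F^{\mathrm{ab}})[p^{\infty}]$ is finite.

Let $\cS=\varprojlim\Sel_{p^{n}}(F,B)\subset H^{1}(F,T)$ and let $k$ be its
rank over $\Zp$.

\begin{lemma}
There are $\tau_{1},\ldots,\tau_{k}\in G_{F'}$ for which the map
$$e:\cS\to\bigoplus_{i=0}^{k}T/(\tau_{i}-1)T,\qquad
y\mapsto(y(\tau_{i}))_{i}$$
has finite kernel and cokernel.
\end{lemma}
\begin{proof}
We have $H^{1}(F(B[p^{\infty}])/F,V)=0$, since the Galois group contains a
nontrivial homothety. The group $G_{F}$ acts on the abelian group
$\Gal(F''/F(B[p^{\infty}]))$ by the cyclotomic character, so this group has
no nonzero equivariant map to the irreducible representation $V$. Hence
restriction embeds $H^{1}(F,V)$ in $\Hom_{G_{F}}(G_{F''},V)$.

Each $h\in G_{F''}$ gives a linear form $y\mapsto y(h\tau)=y(h)+y(\tau)$ on
$\cS\otimes\Qp$ with values in the line $V/(\tau-1)V$. If all of these vanish
at $y$, then $y(G_{F''})\subset(\tau-1)V$. The span of $y(G_{F''})$ is
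$G_{F}$-stable, so it is zero, and $y=0$. Thus these forms span the dual of
$\cS\otimes\Qp$. Take for $\tau_{1},\ldots,\tau_{k}$ elements $h\tau$ giving
a basis, and note that $T/(\tau_{0}-1)T$ is finite.
\end{proof}

Fix $a\geq 1$ such that $p^{a}$ kills $B(F^{\mathrm{ab}})[p^{\infty}]$ and the
quotient of $\Sel(F,B)$ by its divisible part, and such that there is a map
$e'$ with $ee'=p^{a}$ and $e'e=p^{a}$.

Let $t\geq 1$. Take a finite Galois extension of $F$ which contains
$\mu_{p^{t}}$, $U^{1/p^{t}}$ and $B[p^{t}]$, and through which the reductions
modulo $p^{t}$ of the cocycles representing $\cS$ factor. By the Chebotarev
theorem there are primes $\q_{0},\ldots,\q_{k}\notin S$, of degree one and of
distinct residue characteristics, with Frobenius elements
$\tau_{0},\ldots,\tau_{k}$ in this extension. Write $Q$ for the set of these
primes. For $n\leq t$ we have
$H^{1}_{\ur}(F_{\q_{i}},B[p^{n}])=T/(p^{n},\tau_{i}-1)T$, and the
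localization of $\cS$ at $Q$ is the reduction of $e$.

The maximal abelian extension of $F$ of conductor dividing $\q_{i}$ and split
at $S$ has Galois group $(\mathcal{O}_{F}/\q_{i})^{\times}/U$. By the choice of
$\q_{i}$ this group surjects onto $\Z/p^{t}$. Adding the resulting $k+1$
characters, we get a cyclic extension $L/F$ of degree $p^{t}$ which is split
at $S$, totally ramified at $Q$, and unramified elsewhere. Let $\sigma$
generate $\Delta=\Gal(L/F)$ and put $Y=\sigma-1$.

\subsection{Descent}

\begin{lemma}\label{lemma:descent}
Let $n\leq t$. If $s\in\Sel(L,B)$ satisfies $p^{n}s=Y^{2}s=0$, then
$p^{5a}Ys=0$.
\end{lemma}
\begin{proof}
The map $\Sel_{p^{n}}(L,B)\to\Sel(L,B)[p^{n}]$ is surjective, and its kernel
$B(L)[p^{\infty}]/p^{n}$ is killed by $p^{a}$. If $\tilde{s}$ lifts $s$, then
$p^{a}Y\tilde{s}$ is $\Delta$-invariant. Since $p^{a}$ kills
$H^{2}(\Delta,B(L)[p^{n}])$, the class $p^{2a}Y\tilde{s}$ is the restriction
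of some $c\in H^{1}(F,B[p^{n}])$.

The class $c$ satisfies the Selmer condition at $S$, where $L/F$ is split. It
also does so outside $S\cup Q$, where $L/F$ is unramified and the condition is
to be unramified. For $\q\in Q$ the extension $L_{\q}/F_{\q}$ is totally
ramified, so that restriction is an isomorphism
\begin{equation}\label{eq:ur}
H^{1}_{\ur}(F_{\q},B[p^{n}])\cong H^{1}_{\ur}(L_{\q},B[p^{n}]).
\end{equation}
Thus $\Delta$ acts trivially on the right side, and $Y\tilde{s}$ is locally
trivial at $\q$. That is, $c_{\q}$ dies over $L_{\q}$.

The local Selmer conditions are their own annihilators under the Tate
pairings. Global reciprocity therefore gives
$\sum_{\q\in Q}\langle c_{\q},y_{\q}\rangle=0$ for all $y\in\cS$. As $p^{a}$
kills the cokernel of $e$, each $p^{a}c_{\q}$ is orthogonal to the unramified
classes. It is thus unramified, and so is zero by (\ref{eq:ur}). Hence
$p^{a}c$ lies in $\Sel_{p^{n}}(F,B)$ and is trivial at $Q$.

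The cokernel of $\cS\to\Sel_{p^{n}}(F,B)$ embeds in the quotient of
$\Sel(F,B)$ by its divisible part. So $p^{2a}c$ is the reduction of some
$y\in\cS$, and $e(y)$ is divisible by $p^{n}$. Then
$p^{a}y=e'e(y)\in p^{n}\cS$, whence $p^{3a}c=0$ and $p^{5a}Y\tilde{s}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Let $X$ be the Pontryagin dual of $\Sel(L,B)$, a module over $\Zp[[Y]]$. By
Nakayama's lemma it is generated by $\dim\Sel(L,B)[p]^{\Delta}$ elements. The
cohomology groups of the cyclic group $\Delta$ in a module of dimension at
most $2g$ have dimension at most $2g$. Hence this number is at most
$$\dim\Sel_{p}(L,B)^{\Delta}+2g\leq\dim H^{1}(F_{S\cup Q}/F,B[p])+4g\leq d,$$
where $d=\dim H^{1}(F_{S}/F,B[p])+2g(k+3)$. Neither $a$ nor $d$ depends on
$t$. We now take $n=5ad+1$ and $t=n+d$.

By Lemma~\ref{lemma:descent} we have $p^{5a}YX\subset(p^{n},Y^{2})X$. Writing
this out on $d$ generators, we find matrices $P_{1},P_{2}$ over $\Zp[[Y]]$
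such that $X$ is killed by
$$D=\det(p^{5a}Y-p^{n}P_{1}-Y^{2}P_{2})\equiv p^{n-1}Y^{d}
\pmod{(p^{n},Y^{d+1})}.$$
Suppose that every nontrivial character of $\Delta$ occurs in
$X\otimes\bar{\Q}_{p}$. Then $YD$ is divisible by $(1+Y)^{p^{t}}-1$, which
lies in $(p,Y)^{t+1}\subset(p^{n},Y^{d+2})$. This contradicts the congruence.

So some nontrivial character $\psi$ of $\Delta$ does not occur. Neither do the
other characters of the same order, as they are conjugate to $\psi$ over
$\Qp$. This proves (3), and (1) and (2) hold by the construction of $L$.
\end{proof}

\section{Residual Selmer groups}\label{s2}

Fix a decomposition group $G_{p}\subset G_{\Q}$ with inertia group $I_{p}$,
and a complex conjugation $c$. Let $\omega$ be the cyclotomic character
modulo $p$. Put $\Omega=\Lambda/p\cong\Fp[[T]]$ and let $\cF$ be its field of
fractions.

\subsection{Ordinary modules}

\begin{defn}
A finite $\Zp[G_{\Q}]$-module $N$ is \emph{ordinary} if it has a
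$G_{p}$-submodule $N^{+}$ such that $I_{p}$ acts trivially on $N/N^{+}$ and by
$\omega$ on the composition factors of $N^{+}$. Its \emph{degree} is
$$\delta(N)=\len N^{c=-1}-\len N/N^{+}.$$
We call $N$ \emph{semistable} if $\delta(N)=0$ and $\delta(C)\leq 0$ for all
submodules $C$ of $N$.
\end{defn}

Since $\omega$ is nontrivial on $I_{p}$, the submodule $N^{+}$ is unique,
subquotients of ordinary modules are ordinary, and $N\mapsto N^{+}$ is an
exact functor. Thus $\delta$ is additive in exact sequences. We have
$\delta(\mu_{p})=1$ and $\delta(\Fp)=-1$. If $A/\Q$ has good ordinary reduction
at $p$, then $A[p^{n}]$ is ordinary of degree zero and $A[p^{n}]^{+}$ is the
kernel of reduction.

For a cofinitely generated $\Omega$-module $D$ put
$D_{\cF}=\Hom_{\Omega}(D^{\vee},\cF)$. This is an exact covariant functor which
kills exactly the finite modules. Let $N$ be ordinary with $pN=0$, and let
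$\Sigma$ be a finite set containing $p$, $\infty$ and the primes ramified in
$N$. Set
$$\cH^{i}(N)=H^{i}(\Q_{\Sigma}/\Qi,N)_{\cF},\qquad
\cH^{1}_{p}(N/N^{+})=H^{1}(\Q_{\infty,p},N/N^{+})_{\cF},$$
$$r(N)=\dim_{\cF}\ker\bigl(\cH^{1}(N)\to\cH^{1}_{p}(N/N^{+})\bigr).$$
Each prime $\ell\neq p$ has finitely many primes of $\Qi$ above it, and the
local cohomology of $N$ at these primes is finite. Hence $r(N)$ is independent
of $\Sigma$.

At the $n$th layer of $\Qi$ the dimension of each cohomology group is $p^{n}$
times the corank of its limit, up to a bounded error, by the
Hochschild--Serre sequence. Tate's Euler characteristic formulas therefore
give, as in \cite{G1},
\begin{equation}\label{eq:euler}
\begin{aligned}
\dim\cH^{1}(N)-\dim\cH^{2}(N)&=\dim N^{c=-1},\\
\dim\cH^{1}_{p}(N/N^{+})&=\dim N/N^{+}.
\end{aligned}
\end{equation}
In particular $r(N)\geq\delta(N)$. Since $\cH^{0}$ vanishes, we also have
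$r(C)\leq r(N)$ for $C\subset N$.

\subsection{Isogenies}

\begin{proposition}\label{prop:isog}
Let $A/\Q$ have good ordinary reduction at $p$. Assume that $\Sel(\Qi,A)$ is
cotorsion and that $A[p]$ is semistable. Then every $A'$ isogenous to $A$
satisfies
$$\mu(A')\geq\mu(A)\geq r(A[p]).$$
\end{proposition}
\begin{proof}
By \cite[Proposition 4.3]{CG}, a class satisfies the Selmer condition at the
prime of $\Qi$ above $p$ exactly when it dies in the cohomology of
$A[p^{\infty}]/A[p^{\infty}]^{+}$. Passing from $p$-torsion to $p$-divisible
coefficients changes the $p$-torsion of each $H^{1}$ by a finite group, and the
conditions away from $p$ cut out a subgroup of finite index. Thus $r(A[p])$ is
the $\Omega$-corank of $\Sel(\Qi,A)[p]$, and this is at most $\mu(A)$.

Let $C$ be the $p$-primary part of the kernel of an isogeny $A\to A'$. The
isogeny formula of Schneider \cite{Sch} and Perrin-Riou \cite{PR} states that
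$$\mu(A)-\mu(A')=\delta(C).$$
Multiplication by $p^{i}$ embeds $C[p^{i+1}]/C[p^{i}]$ in $A[p]$. Each of these
quotients therefore has degree at most zero, and so does $C$.
\end{proof}

The principle behind Greenberg's conjecture thus predicts that $r(A[p])=0$
whenever $A[p]$ is semistable. We now construct a semistable module with
$r>0$.

\subsection{Eisenstein extensions}

Let $\cZ$ be the space of continuous cocycles $x:G_{\Q}\to\Fp(\omega^{-1})$
which vanish identically on $G_{p}$. It is isomorphic to the kernel of
$$H^{1}(\Q,\Fp(\omega^{-1}))\to H^{1}(\Qp,\Fp(\omega^{-1})).$$
By Kummer theory the source is an eigenspace of $\Q(\mu_{p})^{\times}/p$. It is
infinite, since each completely split prime contributes to every eigenspace.
The target is finite, so $\cZ$ has infinite dimension. Restriction embeds
$\cZ$ in $\Hom(G_{\Q(\mu_{p})},\Fp)$.

For an $a\times b$ matrix $\xi$ with entries in $\cZ$, let $M_{\xi}$ be
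$\Fp^{a}\oplus\Fp^{b}$ with the action
$$\sigma(u,w)=\bigl(u+\omega(\sigma)\xi(\sigma)w,\ \omega(\sigma)w\bigr).$$
This is an extension of $\mu_{p}^{b}$ by $\Fp^{a}$ which is split over $G_{p}$.
It is ordinary, with $M_{\xi}^{+}=0\oplus\Fp^{b}$.

\begin{lemma}\label{lemma:beta}
Let $\cZ_{0}\subset\cZ$ be a subspace of finite dimension. There is an
$\Fp$-linear map $\beta:\cZ_{0}\to\cF$ such that, for each $a\times b$ matrix
$\xi$ with entries in $\cZ_{0}$,
$$r(M_{\xi})\geq\dim_{\cF}\ker\bigl(\beta(\xi):\cF^{b}\to\cF^{a}\bigr).$$
Here $\beta$ is applied to each entry.
\end{lemma}
\begin{proof}
Choose $\Sigma$ outside which all of $\cZ_{0}$ is unramified. The field $\Qi$ is
the maximal pro-$p$ extension of $\Q$ unramified outside $p$. It follows that
$H^{1}(\Q_{\Sigma}/\Qi,\Fp)$ embeds in the finite product of the local
cohomology groups at the primes above $\Sigma\setminus\{p\}$. Hence
$\cH^{1}(\Fp)=0$. By (\ref{eq:euler}) we then have $\cH^{2}(\Fp)=0$,
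$\dim\cH^{1}_{p}(\Fp)=1$ and $\cH^{1}(\mu_{p})\neq 0$.

Consequently $\cH^{1}(M_{\xi})\to\cH^{1}(\mu_{p})^{b}$ is an isomorphism, and
$r(M_{\xi})$ is the dimension of the kernel of
$$\partial(\xi):\cH^{1}(\mu_{p})^{b}\cong\cH^{1}(M_{\xi})\to
\cH^{1}_{p}(M_{\xi}/M_{\xi}^{+})=\cH^{1}_{p}(\Fp)^{a}.$$
The construction $\partial$ respects block diagonal sums. For matrices
$P_{1},P_{2}$ over $\Fp$, the maps $(u,w)\mapsto(P_{1}u,w)$ and
$(u,w)\mapsto(u,P_{2}w)$ are morphisms $M_{\xi}\to M_{P_{1}\xi}$ and
$M_{\xi P_{2}}\to M_{\xi}$. Therefore
$\partial(P_{1}\xi P_{2})=P_{1}\partial(\xi)P_{2}$. Every $\xi$ is obtained in
this way from the diagonal matrix formed by its entries, and every linear
combination of elements of $\cZ_{0}$ from the diagonal matrix formed by those
elements. So $\partial(\xi)$ is the matrix $(\partial(\xi_{ij}))$, and
$\partial$ is linear on $\cZ_{0}$.

Fix a nonzero $z\in\cH^{1}(\mu_{p})$, identify $\cH^{1}_{p}(\Fp)$ with $\cF$, and
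set $\beta(x)=\partial(x)z$. The restriction of $\partial(\xi)$ to
$(\cF z)^{b}$ is then $\beta(\xi)$.
\end{proof}

Choose linearly independent $x_{1},x_{2},x_{3}\in\cZ$, and let $M=M_{\xi}$ with
$\xi$ the matrix (\ref{eq:skew}). Let $M^{*}=\Hom(M,\mu_{p})$.

\begin{proposition}\label{prop:M}
The modules $M$ and $M^{*}$ are semistable, and $r(M)\geq 1$.
\end{proposition}
\begin{proof}
The matrix $\beta(\xi)$ is skew-symmetric of odd size, hence singular. So
$r(M)\geq 1$ by Lemma~\ref{lemma:beta}.

Let $C\subset M$ be a submodule, let $C_{1}=C\cap\Fp^{3}$, and let $C_{2}$ be
the image of $C$ in $\mu_{p}^{3}$. Then $\delta(C)=\dim C_{2}-\dim C_{1}$; in
particular $\delta(M)=0$. For $\sigma\in G_{\Q(\mu_{p})}$ we have
$$(\sigma-1)(u,w)=(x(\sigma)\times w,0),$$
where $x=(x_{1},x_{2},x_{3})$ and $\times$ is the cross product. By linear
independence $x(\sigma)$ takes every value in $\Fp^{3}$. So $C_{1}$ contains the
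plane $w^{\perp}$ for each nonzero $w\in C_{2}$. Hence $\dim C_{1}\geq 2$ if
$\dim C_{2}=1$, and $\dim C_{1}=3$ if $\dim C_{2}\geq 2$. In all cases
$\delta(C)\leq 0$.

Finally, $M^{*}$ is also an extension of $\mu_{p}^{3}$ by $\Fp^{3}$ which is
split over $G_{p}$. Its submodules are the $(M/C)^{*}$, of degree
$-\delta(M/C)=\delta(C)\leq 0$.
\end{proof}

\section{Galois deformations}\label{s3}

\subsection{Lifts}

Fix $m\geq 1$ and put $N=(M\oplus M^{*})^{m}$ and $g=6m$. Evaluation gives a
perfect alternating equivariant pairing $N\times N\to\mu_{p}$.

We use the theorem of Moret-Bailly \cite{MB} in the following form
\cite[Proposition 2.1]{HSBT}. Let $X$ be a smooth geometrically connected
variety over $\Q$, and for finitely many places $v$ let
$\mathcal{U}_{v}\subset X(\Q_{v})$ be nonempty and open. Then there are a finite
Galois extension $F/\Q$, in which these places split completely, and a point of
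$X(F)$ which lies in $\mathcal{U}_{v}$ at every place above each $v$. The use of
auxiliary Frobenius conditions below is the method of Ekedahl \cite{Ek}.

\begin{proposition}\label{prop:lift}
There are a totally real Galois extension $F/\Q$, in which $p$ splits
completely, and a principally polarized abelian variety $B/F$ such that:
\begin{enumerate}
\item $B[p]\cong N|_{G_{F}}$, and $G_{F}$ and $G_{\Q}$ have the same image in
$\GL(N)$;
\item $B$ has good ordinary reduction at all primes above $p$;
\item the image of $G_{F}$ is open in $\GSp_{2g}(\Zp)$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $X/\Q$ classify principally polarized abelian varieties $B$ of dimension
$g$ with a symplectic isomorphism $N\cong B[p]$. As $p\geq 3$ this is a fine
moduli space. It is a form of a connected Siegel modular variety, so it is
smooth and geometrically connected.

There is an elliptic curve over $\Fp$ with trace of Frobenius $1$. Its
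canonical lift $E_{0}/\Qp$ has $E_{0}[p]\cong\Fp\oplus\mu_{p}$. As a
$G_{p}$-module $N$ is $\Fp^{g}\oplus\mu_{p}^{g}$, and both summands are
necessarily Lagrangian. So $E_{0}^{g}$ gives a point of $X(\Qp)$. Let
$\mathcal{U}_{p}$ be the open set of points with good ordinary reduction.
Likewise the eigenspaces of $c$ on $N$ are Lagrangian, so the $g$th power of any
real elliptic curve gives a point of $\mathcal{U}_{\infty}=X(\mathbf{R})$.

Let $G\subset\GSp_{2g}(\Z/p^{2})$ be the image of $\pi_{1}(X)$ acting on the
$p^{2}$-torsion of the universal abelian variety. It contains the geometric
monodromy group, which is the kernel of
$\Sp_{2g}(\Z/p^{2})\to\Sp_{2g}(\Z/p)$, and it surjects onto the image of
$G_{\Q}$ in $\GL(N)$. Spread $X$ out to a smooth scheme over an open part of
$\operatorname{Spec}\Z$. By the Chebotarev theorem for schemes \cite{Se1},
each conjugacy class of $G$ is the Frobenius class of an $\F_{\ell}$-point for
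infinitely many $\ell$. Choose such a point for each class, with distinct
primes $\ell\neq p$, and let $\mathcal{U}_{\ell}$ be the set of its lifts to
$\Z_{\ell}$.

Moret-Bailly's theorem now gives $F$ and $B$ satisfying (2), with
$B[p]\cong N|_{G_{F}}$. The image of $G_{F}$ in $G$ meets every conjugacy
class, so it is all of $G$. This gives (1).

Let $\mathfrak{h}\subset\mathfrak{sp}_{2g}(\Qp)\oplus\Qp$ be the Lie algebra of
the $p$-adic image. For each $Z\in\mathfrak{sp}_{2g}(\Fp)$ the image contains an
element congruent to $1+pZ$ modulo $p^{2}$. Taking logarithms and applying
Nakayama's lemma, we see that $\mathfrak{h}$ projects onto
$\mathfrak{sp}_{2g}$. It therefore contains
$[\mathfrak{h},\mathfrak{h}]=\mathfrak{sp}_{2g}$. The multiplier is the
cyclotomic character, so $\mathfrak{h}=\mathfrak{gsp}_{2g}$.
\end{proof}

\subsection{Isogeny classes}

\begin{proof}[Proof of Theorem~\ref{mt1}]
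Take $F$ and $B$ from Proposition~\ref{prop:lift}. Let $S$ consist of all primes
of $F$ above a finite set of rational primes, which we choose to include $p$,
the primes ramified in $F$, and those below the bad primes of $B$. Let $\psi$
and $\q_{0}$ be given by Theorem~\ref{thm:twist}, and put
$$A=\Res_{F/\Q}B_{\psi}.$$
Since $p$ splits completely in $F$ and $\psi$ is trivial above $p$, the variety
$A$ has good ordinary reduction at $p$. The group $\Sel(\Q,A)=\Sel(F,B_{\psi})$
is finite, so (2) follows from the control theorem.

The prime $\ell$ below $\q_{0}$ splits completely in $F$. The inertia group at
$\q_{0}$ acts on $V_{p}B\otimes\psi$ by the nontrivial character $\psi$, and
trivially on its conjugates by the nontrivial elements of $\Gal(F/\Q)$. By
Mackey's criterion the representations $\Ind_{F}^{\Q}(V_{p}B\otimes\psi')$, for
$\psi'$ conjugate to $\psi$ over $\Qp$, are absolutely irreducible. They are
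distinguished by the action of inertia at $\ell$. Their sum is
$V_{p}A\otimes\bar{\Q}_{p}$ and they are permuted transitively by $G_{\Qp}$
acting on coefficients, which proves (1). Moreover $A$ has bad reduction at
$\ell$, and $\ell$ can be made to avoid any finite set by enlarging $S$. So we
obtain infinitely many isogeny classes.

We next show that $A[p]=\Ind_{F}^{\Q}B_{\psi}[p]$ is semistable. As a
$G_{F}$-module it is a sum of conjugates of $B_{\psi}[p]$. Since $N$ is a
$G_{\Q}$-module, each conjugate has a filtration with quotients $M$ and $M^{*}$.
Let $C\subset A[p]$ be a $G_{\Q}$-submodule, and give it the induced filtration.
The graded pieces are $G_{F}$-submodules of $M$ or $M^{*}$, hence
$G_{\Q}$-submodules by Proposition~\ref{prop:lift}(1). Each has degree at most
zero by Proposition~\ref{prop:M}. The degree depends only on the actions of $c$
and $I_{p}$, and both lie in $G_{F}$. Therefore $\delta(C)\leq 0$.

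Finally, $B[p]$ is a submodule of $B_{\psi}[p]$, so we have inclusions of
$G_{\Q}$-modules
$$M^{m}\subset N\subset\Ind_{F}^{\Q}B[p]\subset A[p].$$
Thus $r(A[p])\geq m\,r(M)\geq m$, and Proposition~\ref{prop:isog} gives (3).
\end{proof}

Since $\mu(A')>0$, the group $\Sel(\Qi,A')[p]$ has positive $\Omega$-corank. By
the control theorem $\dim\Sel(\Q_{n},A')[p]\geq p^{n}-O(1)$, while the rank of
$A'(\Q_{n})$ is bounded. This gives the statement on Tate--Shafarevich groups
made after Theorem~\ref{mt1}.

\subsection{Imaginary quadratic fields}

Now let $p=3$, let $K$ be as in Theorem~\ref{mt2}, and let $\varepsilon$ be its
quadratic character. The character $\omega\varepsilon$ is even, and it agrees
with $\omega$ on $G_{3}$.

\begin{lemma}\label{lemma:even}
There is a surjective $\rho_{0}:G_{\Q}\to\GL_{2}(\F_{3})$ with determinant
$\omega\varepsilon$ and with $\rho_{0}|_{G_{3}}\cong\omega\oplus 1$.
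\end{lemma}
\begin{proof}
We have $\GL_{2}(\F_{3})=Q_{8}\rtimes S_{3}$, the determinant being the sign of
$S_{3}$. The group $H^{1}(\Q,\F_{3}(\omega\varepsilon))$ is infinite, so it has a
nonzero class which is trivial at $3$. This class defines an $S_{3}$-extension
$K_{1}/\Q$ with sign $\omega\varepsilon$, in which $3$ is ramified with
decomposition group of order two.

By Shafarevich's theorem in the form \cite[Theorem 9.6.7]{NSW}, a split
embedding problem over $K_{1}/\Q$ whose kernel is a $2$-group has a proper
solution $K_{2}$ in which the primes ramified in $K_{1}/\Q$ split completely in
$K_{2}/K_{1}$. Applied to $Q_{8}\rtimes S_{3}$, this gives a surjection
$\rho_{0}$ such that $\rho_{0}(G_{3})$ has order two. As the determinant on
$G_{3}$ is $\omega$, the lemma follows.
\end{proof}

Let $\rhob=\rho_{0}|_{G_{K}}$. It has determinant $\omega$. It is surjective,
because the only quadratic field cut out by $\rho_{0}$ is real. At each prime
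above $3$ we take as Borel subgroup the stabilizer of the $\omega$-line.

A nearly ordinary deformation of $\rhob$ has an associated divisible module $D$,
with submodules $D_{w}^{\crit}$ lifting these lines. Recall from \cite{W} that
$\Sel_{\crit}$ consists of the classes in $H^{1}(K_{\infty},D)$ which are locally
trivial at all $w\nmid 3$ and die in $H^{1}(I_{w},D/D_{w}^{\crit})$ for
$w\mid 3$.

\begin{proof}[Proof of Theorem~\ref{mt2}]
Elliptic curves with a symplectic isomorphism $\rhob\cong E[3]$ are classified by
a form over $K$ of the modular curve $Y(3)$. Its compactification has genus zero
and carries the Hodge bundle, which has degree one, so it is $\mathbf{P}^{1}_{K}$.
The canonical lift $E_{0}$ used above gives a point with good ordinary reduction
over both completions of $K$ above $3$. Weak approximation then provides
infinitely many curves $E$ as in the theorem.

Since $\det\rho_{0}(c)=1$ we have $\rho_{0}(c)=\pm 1$. Let $N_{0}$ be whichever of
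$\rho_{0}$ and $\rho_{0}\otimes\varepsilon$ has $c$ acting by $-1$. It is
ordinary, it restricts to $\rhob$, and $\delta(N_{0})=2-1=1$. So
$r(N_{0})\geq 1$. Thus infinitely many classes in
$H^{1}(\Q_{\Sigma}/\Qi,N_{0})$ die in $H^{1}(\Q_{\infty,3},N_{0}/N_{0}^{+})$, and a
subgroup of finite index among them is locally trivial away from $3$.
Restriction to $K_{\infty}$ is injective, and the map from
$H^{1}(K_{\infty},\rhob)$ to $H^{1}(K_{\infty},D)$ has finite kernel. Hence
$\Sel_{\crit}$ has infinite $3$-torsion. For an abelian variety with good
ordinary reduction the usual Selmer group is a subgroup of $\Sel_{\crit}$ by
\cite{CG}, and it contains the classes just constructed. This proves (1).

As $\rhob$ is surjective, $E$ has no complex multiplication, and its $3$-adic
image is open by Serre's theorem \cite{Se2}. Theorem~\ref{thm:twist} gives
infinitely many characters $\psi$ of $3$-power order, trivial above $3$, for
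which $\Sel(K_{\infty},E_{\psi})$ is cotorsion. The representation
$T_{3}E\otimes\psi$ is a nearly ordinary deformation of $\rhob$ with
$D=E_{\psi}[3^{\infty}]$. The quotient of its critical Selmer group by
$\Sel(K_{\infty},E_{\psi})$ embeds in
$\bigoplus_{w\mid 3}H^{1}(G_{w}/I_{w},D/D_{w}^{\crit})$, which is cofinitely
generated over $\Z_{3}$. This proves (2).

For (3), the reduction map $\GL_{2}(\Z_{3})\to\GL_{2}(\F_{3})$ has a homomorphic
section, so $N_{0}$ lifts to a representation of $G_{\Q}$ over $\Z_{3}$ with finite
image. On this lift $c$ acts by $-1$, and $G_{3}$ acts by the sum of the trivial
character and the quadratic character lifting $\omega$. Its restriction to
$G_{K}$ is an absolutely irreducible nearly ordinary deformation of $\rhob$. Let
$D$ be the associated divisible module. By \cite[Propositions 1--3]{G1} the
$\Lambda$-corank of $H^{1}(\Q_{\Sigma}/\Qi,D)$ is at least $2$, that of
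$H^{1}(\Q_{\infty,3},D/D^{\crit})$ is $1$, and the local groups away from $3$ have
corank $0$. The Selmer group over $\Qi$ therefore has positive corank, and it
injects into $\Sel_{\crit}$ over $K_{\infty}$.
\end{proof}

\end{document}
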